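\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\def\la{\lambda}
\def\R{\mathbb{R}}
\def\Om{\Omega}
\def\om{\omega}
\def\E{\mathcal{E}}
\def\J{\mathcal{J}}
\def\I{\mathcal{I}}
\def\G{\mathcal{G}}

\title[Convex combinations of bending and stretching]{Convex combinations of bending and stretching,\\ Rayleigh's conjecture under tension\\ and attainable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We minimize, among open sets of $\R^N$ of given measure, the first eigenvalue of a convex combination of the energies of a clamped plate and of a membrane. This is Rayleigh's problem for a clamped plate under tension. In dimensions two and three we prove that the ball is the only minimizer for every tension, with no assumption on the set or on the sign of the eigenfunction. In higher dimensions we prove the same above an explicit threshold. For zero tension and $N\geq4$ we show that a minimizer with connected $C^4$ boundary must be a ball. As an application we describe the lower boundary of the set of attainable pairs of energies.
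\end{abstract}

\maketitle

\paragraph{\textbf{Keywords:}} Clamped plate, tension, Faber--Krahn inequality, attainable set.

\smallskip
\paragraph{\textbf{Mathematics Subject Classification:}} 35P15, 35J40, 49Q10, 74K20.

\section{Introduction}

Two of the oldest questions in spectral optimization are due to Lord Rayleigh, who predicted that the disk has the lowest fundamental tone both among membranes and among clamped plates of given area. The first prediction is the \emph{Faber--Krahn inequality}. The second is harder, because symmetrization does not act on $H^2$ and the first eigenfunction of a plate may change sign.

A plate under tension lies between these two models. For $t\in(0,1]$ and an open set $\Om\subset\R^N$ of finite measure, $N\geq2$, its first eigenvalue is
\begin{equation}\label{Ft}
F_t(\Om):=\min_{u\in H^2_0(\Om)\setminus\{0\}}
\frac{t\int_\Om(\Delta u)^2+(1-t)\int_\Om|\nabla u|^2}{\int_\Om u^2}.
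\end{equation}
In terms of the \emph{tension} $\tau:=(1-t)/t\geq0$, the number $F_t(\Om)/t$ is the first eigenvalue of $\Delta^2-\tau\Delta$ with the boundary conditions $u=|\nabla u|=0$. Denoting by $B$ the ball of radius one, we study the problem
\begin{equation}\label{P}
\min\{F_t(\Om)\;:\;\Om\subset\R^N\text{ open},\ |\Om|=|B|\}.
\end{equation}

Most of the literature concerns $t=1$. Szeg\H o \cite{Sz} treated eigenfunctions of one sign. Talenti \cite{T2} symmetrized the positive and the negative part separately, obtaining a problem on two balls coupled through a flux. His method was completed by Nadirashvili \cite{Na} in the plane and by Ashbaugh and Benguria \cite{AB} in dimensions two and three; see \cite{BL} for a simpler planar proof. The outcome is the following.

\begin{theorem}[\cite{Na,AB}]
If $N\in\{2,3\}$ and $t=1$, the ball solves \eqref{P}.
\end{theorem}

For $N\geq4$ the method loses a constant \cite{AL}. The operator $\Delta^2-\tau\Delta$ was studied by Kawohl, Levine and Velte \cite{KLV}. Under compression, that is for $\tau<0$, the disk remains optimal if $|\tau|$ is small \cite{ABM}, while the computations in \cite{ABF} indicate that this fails if $|\tau|$ is large. Under tension the ball is the natural candidate, since it is optimal at both ends of the range. As far as we know, however, its optimality among all sets has not been proved for any $t\in(0,1)$ in any dimension. Our main result settles the question in the physical dimensions.

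\begin{theorem}\label{teo.1}
Let $N\in\{2,3\}$ and $t\in(0,1]$. Then $F_t(\Om)\geq F_t(B)$ for every open set $\Om\subset\R^N$ with $|\Om|=|B|$. Equality holds only if $\Om$ is a ball, up to a set of measure zero.
\end{theorem}

Tension creates a specific difficulty for Talenti's scheme. One has to symmetrize with the operator $a-\Delta$, $a>0$, and this \emph{decreases} the flux which couples the two nodal parts. The decrease helps on the larger part, but it has the wrong sign on the smaller one. We therefore treat the two parts differently.

Our treatment has a parallel in the paper of Mazzoleni and Zucco \cite{MZ} on $t\la_1+(1-t)\la_2$, where $\la_i$ are the eigenvalues of the Dirichlet Laplacian. Their idea is to test the minimality of a convex combination with the optimizer of an endpoint, and to estimate what is left through the optimal values for one ball and for two balls $B_-\cup B_+$ of half measure. Here a similar test shows that, for $N\leq3$, the eigenvalue of $B$ grows with $\tau$ at a rate smaller than $\la_2(B_-\cup B_+)$. By the Faber--Krahn inequality, the energy of the smaller nodal part grows at least at that rate. Thus the tension can be removed from the part where it causes trouble. As in \cite{MZ}, the same comparison gives an explicit threshold in every dimension.

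\begin{theorem}\label{teo.2}
Let $N\geq4$ and $T:=(1+10N\la_1(B))^{-1}$. The conclusion of Theorem~\ref{teo.1} holds for all $t\in(0,T]$.
\end{theorem}

We do not solve \eqref{P} for $N\geq4$ and $t>T$. At $t=1$, which is Rayleigh's conjecture in higher dimensions, the minimality condition does identify the regular minimizers.

\begin{theorem}\label{teo.3}
Let $N\geq4$ and $t=1$. If a bounded open set with connected boundary of class $C^4$ solves \eqref{P}, then it is a ball.
\end{theorem}

The closest result is due to Leylekian \cite{Le}. He works under the same regularity assumptions, and we borrow from him the reduction to a second order equation. He needs in addition a condition on the mean value of the eigenfunction, or on the normal derivative of its Laplacian; Theorem~\ref{teo.3} needs neither. Minimizers exist in a weak sense and are bounded \cite{DHN}, but the regularity assumed here is not known.

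Finally, following \cite{MZ}, we read convex combinations as supporting lines of an \emph{attainable set}, in our case
\begin{equation}\label{attainable}
\E:=\Big\{\Big(\int|\nabla u|^2,\int(\Delta u)^2\Big)\;:\;u\in H^2_0(\Om),\ \int u^2=1,\ \Om\text{ open},\ |\Om|=|B|\Big\}.
\end{equation}

The paper is organized as follows. Section~\ref{sec.iso} contains one isoperimetric inequality for each nodal part. Theorems~\ref{teo.1}, \ref{teo.2} and \ref{teo.3} are proved in Section~\ref{sec.comb}. Section~\ref{sec.atta} deals with $\E$, and the Appendix with the numerical constants.

\smallskip
\paragraph{\textbf{Notation}} We write $\om=|B|$, $j_\nu$ for the first positive zero of the Bessel function $J_\nu$, $j=j_{N/2-1}$ and $\la=\la_1(B)=j^2$. The first Dirichlet eigenvalue of a ball of measure $s\om$ is $\Lambda(s):=\la s^{-2/N}$, so that $\Lambda(1/2)=\la_2(B_-\cup B_+)$. The centered ball of radius $r$ is $B_r$. The one of measure $m$ is $B(m)$, and $I(m)$ is its perimeter. For a set $A$ we put $A^\#=B(|A|)$. If $g$ is a function on $A$, of any sign, $g^\#$ is the radially non-increasing function on $A^\#$ with the same distribution. Radial functions are also regarded as functions of $r=|x|$.

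\section{Isoperimetric inequalities with a flux term}\label{sec.iso}

Fix $\tau\geq0$. We begin with the radial problem. Given $b>0$ and $a=b+\tau$, let $\J$ and $\I$ be the smooth radial solutions of
\[
\Delta\J=-b\J,\qquad \Delta\I=a\I,\qquad \J(0)=\I(0)=1 .
\]
Thus $\J$ and $-\J'/r$ are positive multiples of $r^{1-N/2}J_{N/2-1}(\sqrt b\,r)$ and $r^{-N/2}J_{N/2}(\sqrt b\,r)$, while $\I$ is a power series in $r^2$ with positive coefficients.

Since $\Delta^2-\tau\Delta-ab=(\Delta-a)(\Delta+b)$, the number $ab$ is a radial clamped eigenvalue of $B$ exactly when $\J\I'-\J'\I$ vanishes at $r=1$. This expression is positive for $b\leq\la$ and negative for $b=j_{N/2}^2$. From now on $b\in(\la,j_{N/2}^2)$ is its first root, and
\[
a:=b+\tau,\qquad \Gamma=\Gamma(\tau):=ab,\qquad
E(u;A):=\int_A\big((\Delta u)^2+\tau|\nabla u|^2-\Gamma u^2\big).
\]
Then $\Gamma$ is the lowest radial eigenvalue, that is,
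\begin{equation}\label{radial}
E(v;B)\geq0\qquad\text{for every radial }v\in H^2_0(B),
\end{equation}
with equality only for the multiples of $u_\tau:=\I/\I(1)-\J/\J(1)$. As $\J(1)<0$, the function $u_\tau'/r$ is strictly increasing on $(0,1]$. It vanishes at $r=1$, so $u_\tau'<0$ on $(0,1)$.

The only zero of $\J$ in $(0,1]$ is $r_0:=j/\sqrt b$. The functions $P:=-\J'/\J$ and $Q:=\I'/\I>0$ satisfy
\begin{equation}\label{riccati}
P'=b+P^2-\frac{N-1}rP,\qquad Q'=a-Q^2-\frac{N-1}rQ .
\end{equation}
At each of its zeros $P+Q$ has derivative $a+b>0$, and $r=1$ is such a zero. Hence
\begin{equation}\label{sign}
P+Q<0\quad\text{on }(r_0,1).
\end{equation}

\begin{defin}
Let $s_0:=1-r_0^N$. For $s\in[0,s_0)$ and $r=(1-s)^{1/N}$ we set
\[
\varphi(s):=-\frac{Nr^{N-1}}{a+b}\big(P(r)+Q(r)\big).
\]
For $s\geq s_0$ we set $\varphi(s):=+\infty$ and $1/\varphi(s):=0$.
\end{defin}

By \eqref{riccati} we have $\varphi'=1+(P^2-Q^2)/(a+b)$ on $[0,s_0)$, that is,
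\begin{equation}\label{ode}
\varphi'=1+\frac{2Q(r)}{Nr^{N-1}}\,\varphi+\frac{a+b}{(Nr^{N-1})^2}\,\varphi^2,\qquad\varphi(0)=0 .
\end{equation}
In particular $\varphi$ is non-decreasing and $\varphi(s)>s$ for $s>0$.

Let now $u\in H^1_0(\Om)\cap H^2(\Om)$ and $A=\{u>0\}$. We write $u^\#$ for the rearrangement of $u|_A$, extended by zero, and we define the \emph{flux} and the \emph{mass function} of $u$ by
\[
\Phi(u):=-\int_A\Delta u,\qquad U(m):=\int_{B(m)}u^\# .
\]
The next lemma is classical \cite{T1,Ch}. We recall the argument because our data change sign.

\begin{lemma}\label{lemma.talenti}
Assume $|A|>0$. For a.e.\ $m\in(0,|A|)$ there is a set $S_m\subseteq A$ with
\begin{equation}\label{talenti}
|S_m|=m,\qquad\int_{S_m}u=U(m),\qquad -I(m)^2U''(m)\leq-\int_{S_m}\Delta u .
\end{equation}
Moreover, let $\kappa\geq0$ and $g=(\kappa u-\Delta u)|_A$, and let $v\in H^1_0(A^\#)$ solve $\kappa v-\Delta v=g^\#$. Then $U(m)\leq\int_{B(m)}v$ for all $m\leq|A|$. If $\kappa=0$, then $u^\#\leq v$.
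\end{lemma}
\begin{proof}
For $\ell\geq0$ we have $\int_{\{u>\ell\}}|\nabla u|^2=-\int(u-\ell)^+\Delta u$. Since $\Delta u=0$ a.e.\ on every level set of $u$, the right-hand side is of class $C^1$ in $\ell$, and
\[
-\frac d{d\ell}\int_{\{u>\ell\}}|\nabla u|^2=-\int_{\{u>\ell\}}\Delta u\geq0 .
\]
As $u^\#\in H^1(\R^N)$, the function $U'$ is locally absolutely continuous on $(0,\infty)$. Talenti's inequality \cite{T1}, a consequence of the coarea formula and the isoperimetric inequality, states that the left-hand side at $\ell=U'(m)$ is at least $-I(m)^2U''(m)$ for a.e.\ $m$. This gives \eqref{talenti} for any set $S_m$ of measure $m$ lying between $\{u>\ell\}$ and $\{u\geq\ell\}$.

It follows that $-I^2U''+\kappa U\leq\int_{S_m}g\leq\int_{B(m)}g^\#$. Therefore $D(m):=U(m)-\int_{B(m)}v$ satisfies
\[
I^2D''\geq\kappa D,\qquad D(0)=0,\qquad D'(|A|)=0 .
\]
Thus $D$ is convex wherever it is positive. If it were positive at some point, $D'$ would be positive and non-decreasing from that point on, contradicting $D'(|A|)=0$. If $\kappa=0$, then $D''\geq0$, whence $D'\leq0$.
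\end{proof}

The first inequality will be applied to the larger nodal part. The symmetrized function $v$ above need not be positive, so we replace it by the solution of an obstacle problem (for symmetrization of obstacle problems see \cite{BM}).

\begin{prop}\label{prop.large}
Let $u\in H^2_0(\Om)$, $A=\{u>0\}$ and $|A|=(1-s)\om$ with $s\in[0,1)$.
\begin{itemize}
\item[i)] If $s>0$, then $E(u;A)\geq-\Phi(u)^2/(\om\varphi(s))$.
\item[ii)] If $\Phi(u)=0$, then $E(u;A)\geq0$. Equality holds only if $s=0$ and $u^+$ is a translate of a multiple of $u_\tau$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: a radial competitor.} Put $g=(au-\Delta u)|_A$ and $\|y\|_a^2=\int(|\nabla y|^2+ay^2)$. Since $\int_A|\nabla u|^2=-\int_Au\Delta u$, we have
\begin{equation}\label{factor}
\int_Agu=\|u^+\|_a^2,\qquad E(u;A)=\int_Ag^2-(a+b)\int_Agu .
\end{equation}
Let $v$ be the unique maximizer of the strictly concave functional
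\[
\G(y):=2\int_{A^\#}g^\#y-\|y\|_a^2\qquad\text{on }\{y\in H^1_0(A^\#):y\geq0\}.
\]
Comparing $v$ with its multiples gives $\G(v)=\int g^\#v$. By the Hardy--Littlewood and P\'olya--Szeg\H o inequalities,
\begin{equation}\label{chain}
\int g^\#v=\G(v)\geq\G(u^\#)\geq2\int_Agu-\|u^+\|_a^2=\int_Agu>0 .
\end{equation}
The same inequalities and uniqueness show that $v$ is radially non-increasing. Hence $\{v>0\}$ is a ball $B_\rho\subseteq A^\#$. In this ball $av-\Delta v=g^\#$, so $v\in H^2(B_\rho)\cap H^1_0(B_\rho)$. Applying \eqref{factor} to $v$ and using \eqref{chain}, we get
\begin{equation}\label{compare}
E(v;B_\rho)=\int_{B_\rho}(g^\#)^2-(a+b)\int g^\#v\leq E(u;A).
\end{equation}

\emph{Step 2: the flux does not increase.} Let $\Psi:=-N\om\rho^{N-1}v'(\rho^-)\geq0$ be the flux of $v$. We claim that $\Psi\leq\Phi(u)$ if $B_\rho=A^\#$, and that $\Psi=0$ otherwise. In the first case Lemma~\ref{lemma.talenti} with $\kappa=a$ gives
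\[
\Psi=\int_Ag-a\int v\leq\int_Ag-a\int_Au=\Phi(u).
\]
In the second case we use that, by maximality, $av-\Delta v-g^\#$ is a non-negative measure on $A^\#$. Its part on $\partial B_\rho$ has density $v'(\rho^-)\leq0$, so $v'(\rho^-)=0$.

\emph{Step 3: proof of} ii). Whenever $\Psi=0$, the function $v$ belongs to $H^2_0(B)$, and $E(u;A)\geq0$ by \eqref{radial} and \eqref{compare}. By Step 2 this applies if $\Phi(u)=0$. If moreover $E(u;A)=0$, then $v$ is a positive multiple of $u_\tau$, so $s=0$, and the weak inequalities in \eqref{chain} are equalities. Thus $u^\#=v$, and $u^+$ gives equality in the P\'olya--Szeg\H o inequality. Since $u_\tau'<0$ on $(0,1)$, the Brothers--Ziemer theorem \cite{BZ,FV} shows that $u^+$ is a translate of $u^\#$.

\emph{Step 4: proof of} i). By Steps 2 and 3 we may assume $B_\rho=A^\#$, so that $\rho=(1-s)^{1/N}$. If $s\geq s_0$, then $\la_1(B_\rho)\geq b$. Expanding $v$ in Dirichlet eigenfunctions, with coefficients $v_i$, we find
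\[
E(v;B_\rho)=\sum_i\big(\la_i(B_\rho)+a\big)\big(\la_i(B_\rho)-b\big)v_i^2\geq0 .
\]
If $s<s_0$, let $z=\I/\I(\rho)-\J/\J(\rho)$. It solves $\Delta^2z-\tau\Delta z=\Gamma z$, with $z=0$ and $\Delta z=a+b$ on $\partial B_\rho$, and $-\int_{B_\rho}\Delta z=(a+b)\om\varphi(s)$. Write
\[
v=\gamma z+\psi,\qquad\gamma=\frac\Psi{(a+b)\om\varphi(s)},
\]
so that $\psi\in H^2_0(B_\rho)$ is radial. Integration by parts shows that $z$ and $\psi$ are orthogonal for $E$, and that $E(z;B_\rho)=-(a+b)^2\om\varphi(s)$. By \eqref{radial},
\[
E(v;B_\rho)\geq\gamma^2E(z;B_\rho)=-\frac{\Psi^2}{\om\varphi(s)} .
\]
We conclude by \eqref{compare} and $0\leq\Psi\leq\Phi(u)$.
\end{proof}

The second inequality is meant for the smaller nodal part. For $s>0$ and $\theta\in[0,1)$ we set
\begin{equation}\label{h}
\alpha:=\frac{2\la^2}{N^2(N+2)(N+4)},\qquad h(s,\theta):=\frac1s\cdot\frac{\alpha\theta}{1-\theta+\alpha\theta}<\frac1s .
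\end{equation}

\begin{prop}\label{prop.small}
Let $u\in H^2_0(\Om)$, $A=\{u>0\}$ and $|A|=s\om>0$. If $\theta\in[0,1)$ satisfies
\begin{equation}\label{theta}
\Gamma\leq\tau\Lambda(s)+\theta\Lambda(s)^2,
\end{equation}
then
\[
E(u;A)\geq\frac{\Phi(u)^2}\om\Big(\frac1s-h(s,\theta)\Big).
\]
\end{prop}
\begin{proof}
Write $\Lambda=\Lambda(s)$ and $f=-\Delta u|_A$, and let $v\in H^1_0(A^\#)$ solve $-\Delta v=f^\#$. The Faber--Krahn inequality gives $\int_A|\nabla u|^2\geq\Lambda\int_Au^2$, and Lemma~\ref{lemma.talenti} gives $0\leq u^\#\leq v$. Hence, by \eqref{theta},
\[
E(u;A)\geq\int(f^\#)^2-\theta\Lambda^2\int v^2=\sum_i(1-\theta_i)f_i^2,\qquad\theta_i:=\frac{\theta\Lambda^2}{\la_i(A^\#)^2}\leq\theta ,
\]
where $f_i$ are the coefficients of $f^\#$ in an orthonormal basis of Dirichlet eigenfunctions of $A^\#$.

Let $c_i$ be the coefficients of the constant $1$. Then $\Phi(u)=\sum c_if_i$ and $\sum c_i^2=s\om$. Moreover, $\sum c_i^2\la_i(A^\#)^{-2}$ is the squared $L^2(A^\#)$ norm of $(s^{2/N}-|x|^2)/(2N)$, which equals $s\om\alpha/\Lambda^2$. Therefore
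\[
\sum_i\frac{c_i^2}{1-\theta_i}\leq\sum_ic_i^2+\frac1{1-\theta}\sum_i\theta_ic_i^2=s\om\,\frac{1-\theta+\alpha\theta}{1-\theta}=\om\Big(\frac1s-h(s,\theta)\Big)^{-1},
\]
and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Convex combinations of bending and stretching}\label{sec.comb}

\subsection{Basic properties}

Let $(x_\tau,y_\tau)\in\E$ be the point given by $u_\tau/\|u_\tau\|_{L^2}$, and let $k:=\Gamma(0)^{1/4}$. Testing the minimality property \eqref{radial} for the tension $\tau'$ with $u_\tau$, we obtain
\begin{equation}\label{minimality}
\Gamma(\tau')\leq y_\tau+\tau'x_\tau=\Gamma(\tau)+(\tau'-\tau)x_\tau\qquad\text{for all }\tau,\tau'\geq0 .
\end{equation}

\begin{lemma}\label{lemma.basic}
The following properties hold:
\begin{itemize}
\item[i)] $\Gamma$ is increasing, concave and continuous, and $k^4\leq\Gamma(\tau)\leq k^4+\tau k^2$;
\item[ii)] $a\geq k^2$ and $a+b\geq2k^2$;
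\item[iii)] $1-r_0\leq\pi/(2\sqrt\tau)$ for $\tau>0$.
\end{itemize}
\end{lemma}
\begin{proof}
The Cauchy--Schwarz inequality gives $x_0\leq\sqrt{y_0}=k^2$, so i) follows from \eqref{minimality}. Point ii) follows from $a\geq b$ and $ab\geq k^4$. Finally, by \eqref{riccati} and \eqref{sign}, the function $D=-(P+Q)\geq0$ satisfies
\[
-D'=a+b+D^2+2DQ+\frac{N-1}rD\geq\tau+D^2\quad\text{on }(r_0,1],\qquad D(1)=0 .
\]
Hence $\sqrt\tau(1-r)\leq\arctan(D(r)/\sqrt\tau)<\pi/2$ on $(r_0,1]$, which proves iii).
\end{proof}

\begin{lemma}\label{lemma.criterion}
Let $t\in(0,1]$ and $\tau=(1-t)/t$. Assume that for every $s\in(0,1/2]$ there is $\theta\in[0,1)$ satisfying \eqref{theta} and
\begin{equation}\label{criterion}
\frac1s-\frac1{\varphi(s)}>h(s,\theta).
\end{equation}
Then $F_t(\Om)\geq F_t(B)=t\Gamma$ whenever $|\Om|=|B|$, with equality only if $\Om$ is a ball up to a set of measure zero.
\end{lemma}
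\begin{proof}
Suppose $F_t(\Om)\leq t\Gamma$ and let $u$ be a minimizer in \eqref{Ft}. Since $\nabla u$ and $\Delta u$ vanish a.e.\ on $\{u=0\}$ and $\int_\Om\Delta u=0$, we have
\begin{equation}\label{split}
E(u;\{u>0\})+E(u;\{u<0\})\leq0,\qquad\Phi(u)=\Phi(-u)=:\Phi .
\end{equation}
Write $|\{u<0\}|=s\om$ and $|\{u>0\}|=(1-s')\om$, so that $s\leq s'$. Changing the sign of $u$, we may assume that $\{u>0\}$ is the larger of the two sets. Then $s\leq1/2$ and $s'<1$.

If $\Phi\neq0$, then $s>0$. We apply Proposition~\ref{prop.large} to $u$ and Proposition~\ref{prop.small} to $-u$. Since $\varphi(s')\geq\varphi(s)$, the sum in \eqref{split} is at least
\[
\frac{\Phi^2}\om\Big(\frac1s-h(s,\theta)-\frac1{\varphi(s)}\Big)>0,
\]
a contradiction. Thus $\Phi=0$. By the same propositions both terms in \eqref{split} are non-negative, so both vanish. Hence $F_t(\Om)=t\Gamma$, and by Proposition~\ref{prop.large}~ii) the set $\{u>0\}\subseteq\Om$ is a ball of radius one, up to a null set. As $|\Om|=|B|$, so is $\Om$. Finally $F_t(B)\leq t\Gamma$, so the argument applied to $\Om=B$ gives $F_t(B)=t\Gamma$.
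\end{proof}

\subsection{On the optimality of the ball under tension}

\begin{proof}[Proof of Theorem~\ref{teo.1}]
Let $\theta_*:=k^4/\la_2(B_-\cup B_+)^2$. For $N\in\{2,3\}$ we have $\theta_*<1$, see \eqref{values}. Hence $k^2<\Lambda(1/2)\leq\Lambda(s)$ for $s\leq1/2$, and Lemma~\ref{lemma.basic}~i) gives
\[
\Gamma\leq\tau k^2+k^4\leq\tau\Lambda(s)+\theta_*(2s)^{4/N}\Lambda(s)^2 .
\]
So \eqref{theta} holds with $\theta=\theta_*(2s)^{4/N}$, which does not depend on $\tau$. For $s\geq s_0$ condition \eqref{criterion} follows from \eqref{h}. For $s<s_0$ it is checked in Lemma~\ref{lemma.constants}. We conclude by Lemma~\ref{lemma.criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo.2}]
Since $\varphi(s)>s$, Lemma~\ref{lemma.criterion} applies with $\theta=0$ as soon as
\begin{equation}\label{threshold}
\Gamma(\tau)\leq\tau\,\la_2(B_-\cup B_+)=2^{2/N}\la\tau .
\end{equation}
The condition $t\leq T$ means $\tau\geq10N\la$. The identity $N\int y^2=-2\int y\,x\cdot\nabla y$ on $H^1_0(B)$ shows that $\la\geq N^2/4$. As $N\geq4$, Lemma~\ref{lemma.basic}~iii) gives
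\[
\delta:=1-r_0\leq\frac\pi{\sqrt{10}\,N^{3/2}}<\frac1{2N}\leq\frac18 .
\]
From $b=\la/r_0^2$ we get $\log(b/\la)\leq2\delta/(1-\delta)\leq8/(7N)$, and in particular $b\leq e^{2/7}\la<1.34\,\la$. Therefore
\[
\log\frac\Gamma{\la\tau}=\log\frac b\la+\log\Big(1+\frac b\tau\Big)\leq\frac{8/7+0.134}N<\frac{2\log2}N,
\]
which is \eqref{threshold}.
\end{proof}

\subsection{Regular minimizers without tension}

The optimality condition on the boundary prescribes the $L^2$ norm of the eigenfunction. We show that, on any other set, this norm would be too large.

\begin{proof}[Proof of Theorem~\ref{teo.3}]
The set $\Om$ minimizes the scale invariant quantity $|\Om|^{4/N}F_1(\Om)$. We dilate it so that $F_1(\Om)=1$, and we write $\Om^\#=B_R$. Since $F_1(B)\leq k^4$, minimality gives $R\leq k$. Let $u$ be a first eigenfunction. Then $\Delta^2u=u$, and $u\in W^{4,p}(\Om)$ for all $p<\infty$.

\smallskip
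\emph{i) The optimality condition.} Given a smooth vector field $V$, transport $u$ to $(\mathrm{Id}+\epsilon V)(\Om)$. The derivative of the transported function at $\epsilon=0$ is $\dot u=-V\cdot\nabla u$. On $\partial\Om$ it satisfies $\dot u=0$ and $\partial_\nu\dot u=-\Delta u\,V\cdot\nu$. Integrating by parts, we find that the derivative of the Rayleigh quotient is $-\int_{\partial\Om}(\Delta u)^2V\cdot\nu/\int u^2$.

The product of this quotient with the power $4/N$ of the measure is minimal at $\epsilon=0$. Hence $(\Delta u)^2=4\int u^2/(N|\Om|)$ on $\partial\Om$. As $\partial\Om$ is connected, we can normalize $u$ so that
\begin{equation}\label{optim}
\Delta u=1\ \text{ on }\partial\Om,\qquad4\int_\Om u^2=N|\Om| .
\end{equation}
In particular $u$ is not a Dirichlet eigenfunction of the Laplacian, so $\int u^2=\int(\Delta u)^2>\la_1(\Om)^2\int u^2$. By the Faber--Krahn inequality, $R\in(j,k]$.

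\smallskip
\emph{ii) A radial model.} In the rest of the proof $\J,\I,P,Q$ refer to $a=b=1$, and $P,Q$ are evaluated at $R$. Rescaling \eqref{sign}, we get $P+Q\leq0$, with equality only if $R=k$. On $B_R$ define
\[
w_*=\frac\I{\I(R)},\qquad v_*=-\frac\J{\J(R)},\qquad u_*=\frac{v_*+w_*}2 .
\]
Then $\Delta u_*+u_*=w_*$, $u_*(R)=0$ and $2u_*'(R)=P+Q$. Since $\J(R)<0$ and $R<j_{N/2}$, the function $u_*'/r$ is increasing. Therefore $u_*'\leq0$ on $[0,R]$.

Put $\sigma(r)=N\om r^{N-1}$. The identities of Green and Rellich give
\begin{gather*}
2\int v_*w_*=-\sigma(R)(P+Q),\qquad
\int v_*^2=\frac{\sigma(R)}2\big(R(1+P^2)-(N-2)P\big),\\
\int w_*^2=\frac{\sigma(R)}2\big(R(1-Q^2)-(N-2)Q\big).
\end{gather*}
Adding them, and recalling that $P<0<Q$, we obtain
\begin{equation}\label{model}
4\int u_*^2=N|\Om|+\frac{\sigma(R)}2(P+Q)\big(R(P-Q)-N\big)\geq N|\Om|,
\end{equation}
with equality only if $R=k$.

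\smallskip
\emph{iii) A differential inequality.} The function $w=\Delta u+u$ solves $\Delta w=w$ in $\Om$ and $w=1$ on $\partial\Om$, so $0<w<1$. Lemma~\ref{lemma.talenti}, applied to $1-w$ with $\kappa=1$, shows that
\[
\int_Sw\geq W(|S|)\quad\text{for every measurable }S\subseteq\Om,\qquad W(m):=\int_{B(m)}w_* .
\]
We claim that $I^2U''+U\geq W$ a.e.\ on the whole interval $(0,|\Om|)$. For $m<|\{u>0\}|$ this follows from \eqref{talenti}, because $-\Delta u=u-w$. For larger $m$ we have $U''=0$ and
\[
U(m)=\int u^+\geq\int u=\int w\geq W(|\Om|)\geq W(m).
\]
The function $m\mapsto\int_{B(m)}u_*$ satisfies the corresponding equation. Hence, setting $y=u^\#-u_*\in H^1_0(B_R)\cap L^\infty$ and $Y(r)=\int_{B_r}y$, we have
\begin{equation}\label{diffineq}
\sigma y'+Y\geq0\qquad\text{a.e.\ on }(0,R).
\end{equation}

\smallskip
\emph{iv) A positive multiplier.} The operator in \eqref{diffineq} has no maximum principle, since $R>j$, so we argue by duality. Let
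\[
\zeta:=\tfrac14\big(-rv_*'-w_*+(-RP-1)v_*\big),\qquad Z(r):=\int_{B_r}\zeta .
\]
Then $\zeta(R)=0$. From $(\Delta+1)(rv_*')=-2v_*$ we get $\Delta\zeta+\zeta=-\Delta u_*$, that is,
\begin{equation}\label{dual}
\zeta'+Z/\sigma=-u_*' .
\end{equation}

We claim that $Z>0$ on $(0,R]$. By Rayleigh's formula \cite[\S15.51]{Wa}, the inverse fourth powers of the positive zeros of $J_{N/2-1}$ have sum $1/(2N^2(N+2))$. As $N\geq4$, this gives $R^4>j^4>8N(N+2)$. The power series of $\I$ then yields
\[
R\I'(R)-2\I(R)\geq-2+\frac{2R^4}{8N(N+2)}>0 .
\]
Thus $-RP\geq RQ>2$. Since $|\J|\leq1$, we also have $v_*(0)\geq1>w_*(0)$. It follows that $\zeta(0)>0$.

Now $M(r):=\int_{B_r}\J=-\sigma\J'$ is positive on $(0,R]$, and by \eqref{dual}
\[
(M\zeta-Z\J)'=-Mu_*'\geq0,\qquad\text{so that}\qquad\Big(\frac ZM\Big)'=\frac{\sigma(M\zeta-Z\J)}{M^2}\geq0 .
\]
As $Z/M\to\zeta(0)$ for $r\to0$, the claim follows.

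\smallskip
\emph{v) Conclusion.} We integrate by parts, using that $u_*$, $\zeta$ and $y$ vanish at $R$. By \eqref{dual} and \eqref{diffineq},
\[
\int_{B_R}u_*y=-\int_0^Ru_*'Y\,dr=\int_0^R\Big(\zeta'+\frac Z\sigma\Big)Y\,dr=\int_0^R\frac Z\sigma(\sigma y'+Y)\,dr\geq0 .
\]
Consequently $\int(u^+)^2=\int(u_*+y)^2\geq\int u_*^2$. Comparing \eqref{optim} with \eqref{model}, we find that $R=k$ and $u\geq0$. After scaling back to measure $|B|$, we therefore have $\Phi(u)=0$ and $E(u;\{u>0\})=0$. By Proposition~\ref{prop.large}~ii), the set $\Om$ is a ball.
\end{proof}

\section{Remarks on the attainable set}\label{sec.atta}

Whenever Lemma~\ref{lemma.criterion} applies, the set $\E$ in \eqref{attainable} lies above the line $y+\tau x=\Gamma(\tau)$ and touches it at $(x_\tau,y_\tau)$. These supporting lines give a substitute for symmetrization in $H^2$, and the sharp rate at which the bending energy blows up near equality in the Faber--Krahn inequality.

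\begin{theorem}
The following properties hold:
\begin{itemize}
\item[i)] if $N\in\{2,3\}$, $|\Om|=|B|$ and $u\in H^2_0(\Om)$, then there is a radially non-increasing $v\in H^2_0(B)$ with
\[
\int v^2=\int u^2,\qquad\int|\nabla v|^2\leq\int|\nabla u|^2,\qquad\int(\Delta v)^2\leq\int(\Delta u)^2;
\]
\item[ii)] for every $N\geq2$,
\[
\lim_{x\downarrow\la}\,(x-\la)\min\{y:(x,y)\in\E\}=\la^2 .
\]
\end{itemize}
\end{theorem}
\begin{proof}
Let $\tau\to\infty$. Then $b\to\la$ by Lemma~\ref{lemma.basic}~iii), so $P(1)\sim-j/(\sqrt b-j)$. On the other hand $Q(1)\sim\sqrt\tau$. The equation $P(1)+Q(1)=0$ gives $b-\la\sim2\la/\sqrt\tau$, and hence $\Gamma(\tau)-\la\tau\sim2\la\sqrt\tau$. Using \eqref{minimality} with $\tau'=(1\pm\epsilon)\tau$ and then letting $\epsilon\to0$, we obtain
\begin{equation}\label{asymp}
x_\tau-\la\sim\la/\sqrt\tau,\qquad y_\tau=\Gamma(\tau)-\tau x_\tau\sim\la\sqrt\tau .
\end{equation}
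Since $\Gamma(\tau)-\la\tau\to\infty$, the supporting lines show that $x>\la$ on $\E$. Moreover $x_\tau$ is continuous in $\tau$, because $b$ is.

Hence every $x$ slightly larger than $\la$ equals $x_\tau$ for some $\tau$, with $\tau\to\infty$ as $x\downarrow\la$. The lowest point of $\E$ above such an $x$ is $(x_\tau,y_\tau)$, and ii) follows from \eqref{asymp}.

For i), let $u\neq0$ and let $(x,y)\in\E$ be the point given by $u/\|u\|_{L^2}$. If $x\geq x_0$ we take $\tau=0$. Otherwise we choose $\tau$ with $x_\tau=x$. In both cases $x_\tau\leq x$ and $y_\tau\leq y$, so a multiple of $u_\tau$ has the required properties.
\end{proof}

We end with the part of the problem that remains open. It contains Rayleigh's conjecture in higher dimensions.

\begin{conjecture}
For $N\geq4$ the ball solves \eqref{P} also for all $t\in(T,1]$.
\end{conjecture}

\section{Appendix: explicit constants in dimensions two and three}

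We use only the classical values
\[
j=2.4048\ldots,\ \ k=3.1962\ldots\ \ (N=2),\qquad j=\pi,\ \ k=3.9266\ldots\ \ (N=3),
\]
the last being the first positive root of $\tan k=\tanh k$. For $\theta_*=k^4/(2^{4/N}\la^2)$ and the constant $\alpha$ in \eqref{h} they give
\begin{equation}\label{values}
\theta_*<0.79,\ \ \alpha<0.7\ \ (N=2),\qquad\theta_*<0.97,\ \ \alpha<0.62\ \ (N=3).
\end{equation}

\begin{lemma}\label{lemma.constants}
Let $N\in\{2,3\}$, $\tau\geq0$, $0<s\leq1/2$ and $s<s_0$. Then
\[
\eta(s):=\frac1s-\frac1{\varphi(s)}>H(s):=h\big(s,\theta_*(2s)^{4/N}\big).
\]
\end{lemma}
\begin{proof}
Since $a\geq k^2$ and $N\leq3$, \eqref{riccati} gives $Q'\geq k^2-Q^2-2Q/r$. The function $k-1/r$ solves the corresponding equation and tends to $-\infty$ as $r\to0$. By comparison, $Q(r)\geq k-1/r$.

Let $p$ and $\mu$ be continuous functions on $[0,1/2]$ such that, with $r=(1-s)^{1/N}$,
\begin{equation}\label{pmu}
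p(s)\leq\frac{kr-1}{Nr^N},\qquad\mu(s)\leq\frac{2k^2}{N^2r^{2N-2}} .
\end{equation}
By \eqref{ode} and Lemma~\ref{lemma.basic}~ii) we have $\varphi'\geq1+2p\varphi+\mu\varphi^2$. In terms of $\eta$ this reads
\begin{equation}\label{eta}
(s^2\eta)'\geq2ps+s^2\big(\mu-p^2+(\eta-p)^2\big)\geq2ps+s^2(\mu-p^2).
\end{equation}
Moreover $s^2\eta\to0$ as $s\to0$, since $\varphi(s)>s$. To bound $H$ we use \eqref{values} and the fact that $h$ increases with $\alpha$ and with $\theta$.

\smallskip
\emph{The case $N=2$.} For $r\in[1/2,1]$ we have $kr-1\geq3r-1\geq2r^2$. So \eqref{pmu} holds with $p=1$ and $\mu=5$, and \eqref{eta} gives $\eta\geq1+4s/3$. On the other hand, for $s\leq1/2$,
\[
H(s)\leq\frac{0.7\cdot0.79\cdot4s}{1-0.3\cdot0.79}<3s<1+\frac43s .
\]

\smallskip
\emph{The case $N=3$.} The first bound in \eqref{pmu} equals $\frac13\big(k(1-s)^{-2/3}-(1-s)^{-1}\big)$. It is convex on $[0,1/2]$, because $\frac{10}9k(1-s)^{1/3}>2$ there. Using its tangent at $s=0$, and the binomial series for the second bound, we may take
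\[
p=0.975+0.539\,s,\qquad\mu=3.426\Big(1+\frac43s+\frac{14}9s^2+\frac{140}{81}s^3\Big).
\]
Then \eqref{eta} gives $(s^2\eta)'\geq1.95\,s+3.55\,s^2+3.51\,s^3+5.03\,s^4+5.92\,s^5$, whence
\[
\eta(s)\geq0.975+1.18\,s+0.875\,s^2+s^3+0.9\,s^4 .
\]
For $s\leq1/2$ it follows that
\[
(1-0.738\,s)\,\eta(s)\geq0.975+0.46\,s+0.35\,s^3-0.67\,s^5\geq0.975+0.46\,s .
\]
On the other hand $(2s)^{1/3}\leq\frac23(1+s)$ and $(2s)^{4/3}\leq2s$, so
\[
H(s)\leq\frac{2\cdot0.62\cdot0.97\,(2s)^{1/3}}{1-0.38\cdot0.97\,(2s)^{4/3}}\leq\frac{0.802\,(1+s)}{1-0.738\,s} .
\]
Therefore $(1-0.738\,s)(\eta-H)\geq0.173-0.342\,s>0$ for $s\leq1/2$.
\end{proof}

\end{document}
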